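\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The Kobayashi--Ochiai Theorem in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kobayashi and Ochiai proved that a complex Fano manifold of dimension $n$ and index $n$ is a quadric. In positive characteristic this is known if $n\leq 3$, or if the variety is toric. We prove it in every dimension and every characteristic. More generally, we show that if the least anticanonical degree of a rational curve on a smooth Fano $n$-fold $X$ is $n$, then $(-K_X)^n\leq 2n^n$, with equality only for the quadric. It follows that the first theorem of adjunction theory, the Fujita--Ionescu classification of polarized manifolds with $K_X+(n-1)L$ not nef, holds over every algebraically closed field.
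\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The classification of complex projective manifolds by their ample divisors \cite{BS} starts from the theorem of Kobayashi and Ochiai \cite{KO}: if $L$ is ample on an $n$-fold $X$, then $-K_X=(n+1)L$ only for projective space, and $-K_X=nL$ only for the quadric. The purpose of this paper is to prove the characterization of the quadric in positive characteristic.

We work over an algebraically closed field $k$ of arbitrary characteristic. Varieties are integral, $\equiv$ denotes numerical equivalence, and $Q^n\subset\PP^{n+1}$ is a smooth quadric. We assume $n\geq3$, since curves and surfaces are covered by their classification.

The main result is:
\begin{thm}\label{KOthm}
Let $X$ be a smooth projective variety of dimension $n$, and $L$ an ample line bundle with $K_X+nL\equiv 0$. Then $(X,L)\simeq (Q^n,\OO(1))$.
\end{thm}
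In positive characteristic, the corresponding statement for $\PP^n$ is due to Kachi and Koll\'ar \cite{KK}. Theorem \ref{KOthm} was known for threefolds \cite{Meg} and for toric varieties (see \cite{FS}). The usual proofs over $\mathbb{C}$ rely on Kodaira vanishing or on free rational curves, and neither is available in general. Kodaira vanishing fails for smooth Fano varieties (see \cite{Tot} and the references therein), and there is a smooth Fano fourfold with $H^1(\OO)\neq0$ and no free rational curve \cite{WW}. Nor do all of the complex characterizations of $\PP^n$ survive. Litt \cite{Litt} reduced Sommese's conjecture on $\PP^d$-bundles as ample divisors to the statement that only $\PP^n$ has an ample subsheaf in its tangent bundle. Liu \cite{Liu} proved that statement over $\mathbb{C}$, but odd-dimensional quadrics violate it in characteristic two \cite{Wahl,FS}.

We obtain Theorem \ref{KOthm} from a criterion which does not assume that $K_X$ is divisible.
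\begin{thm}\label{volthm}
Let $X$ be a smooth Fano variety of dimension $n$. Suppose that the minimum of $-K_X\cdot C$, over all rational curves $C\subset X$, equals $n$. Then
$$(-K_X)^n\leq 2n^n,$$
and equality holds if and only if $X\simeq Q^n$.
\end{thm}
Theorem \ref{KOthm} in turn completes the extension to all characteristics of the following theorem of Fujita \cite{Fuj} and Ionescu \cite{Ion}.
\begin{thm}\label{adjthm}
Let $X$ be a smooth projective variety of dimension $n$, and $L$ an ample line bundle. If $K_X+(n-1)L$ is not nef, then $(X,L)$ is one of the following:
\begin{enumerate}
\item $(\PP^n,\OO(1))$;
\item $(Q^n,\OO(1))$;
\item $(\PP(\EE),\OO_{\PP(\EE)}(1))$, for an ample vector bundle $\EE$ of rank $n$ on a smooth projective curve.
\end{enumerate}
\end{thm}
We also deduce that sectional genera of smooth polarized varieties are non-negative, and that smooth projective specializations of quadrics are quadrics, including in mixed characteristic.

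\begin{rem}
The closest earlier work is \cite{KK}, where $\PP^n$ is characterized by the length of its rational curves together with its anticanonical volume. Theorem \ref{volthm} is the analogue for quadrics, and we borrow from that paper the idea of comparing degrees with multiplicities. As we recall it, \cite{KK} also reduces Theorem \ref{adjthm} to Theorem \ref{KOthm}. We prove this reduction for completeness and do not claim it as new. We produce sections by the method of Musta\c{t}\u{a}--Schwede \cite{MS} and Murayama \cite{Mur}. Zhuang \cite{Zhu} classifies Fano varieties for which $-K_X$ has Seshadri constant $n$ at a point; our main task is to prove that the Seshadri constant is this large.

Over $\mathbb{C}$, equality always holds in Theorem \ref{volthm}, by Miyaoka's theorem \cite{Miy,DH}. We do not prove this in positive characteristic. Likewise, we obtain only a special case of Sommese's conjecture (Corollary \ref{sommese}).
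\end{rem}

The proof of Theorem \ref{KOthm} goes as follows. Riemann--Roch shows that $L^n$ is even. This forces the curves of $L$-degree one through any point $x$ to sweep out a divisor $D\equiv mL$, whose multiplicity at $x$ is at least its degree $mL^n$. Smoothing a chain of two such curves shows that the multiplicity is at most $2m$. So $L^n=2$ and both estimates are equalities, from which it follows that $L$ has Seshadri constant one at $x$. The trace of Frobenius then makes $L$ globally generated, and $|L|$ embeds $X$ as a quadric.

\section{The Proof}
The three theorems are known in characteristic zero, so we assume that $k$ has characteristic $p>0$. Throughout, $X$ is a smooth projective variety of dimension $n\geq3$. Once a point $x$ is fixed, $\mu:\widetilde X\to X$ denotes the blow-up at $x$, with exceptional divisor $E$, and $\widetilde W$ denotes the strict transform of a subvariety $W$.

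Call the numerical class $\beta$ of a rational curve \emph{unsplit} if it is not a sum of two or more classes of rational curves. By a \emph{$\beta$-curve} we mean a morphism $f:\PP^1\to X$ with $f_*[\PP^1]=\beta$, or its image. We use the following standard facts, all valid in any characteristic.
\begin{enumerate}
\item[(A)] The cone $\overline{NE}(X)$ is generated by its $K_X$-non-negative part and by rational curves $C$ with $0<-K_X\cdot C\leq n+1$ \cite[Theorem 1.24]{KM}.
\item[(B)] Let $V$ be a variety with local complete intersection singularities, and let $f:\PP^1\to V$ meet the smooth locus. Then
$$\dim_{[f]}\Hom(\PP^1,V)\geq -\deg f^*K_V+\dim V$$
\cite[II.1.2, II.1.3]{Kol}.
\item[(C)] Let $\mathcal{C}\to T$ be a flat projective family of connected nodal curves of arithmetic genus zero over a smooth variety, with a section $s$ missing the nodes. Let $f:\mathcal{C}_0\to X$ send $s(0)$ to $x$. Then the scheme of pairs $(t,\ g:\mathcal{C}_t\to X)$ with $g(s(t))=x$ has dimension at least $-\deg f^*K_X+\dim T$ at $[f]$ \cite[II.1.7]{Kol}.
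\item[(D)] If $\beta$ is unsplit, the $\beta$-curves are the fibers of $\PP^1$-bundles over finitely many normal projective varieties. Moreover, let $H$ be an irreducible component of $\Hom(\PP^1,X;0\mapsto x)$ consisting of $\beta$-curves, of dimension $d+1$. The quotient of its normalization by $\operatorname{Aut}(\PP^1,0)$ is a normal projective variety $M$ of dimension $d-1$. It carries a universal $\PP^1$-bundle $\pi:U\to M$, with a section $\sigma\subset U$ and a morphism $u:U\to X$ such that $u(\sigma)=x$ \cite[II.2.14--II.2.16]{Kol}.
\end{enumerate}

In (D), the map $u$ contracts no curve outside $\sigma$. Indeed, such a curve would lie over a curve in $M$. We would then obtain a $\PP^1$-bundle over a smooth curve which maps onto a surface in $X$, with two distinct curves contracted. Both would have negative self-intersection, which is impossible on a ruled surface.

Thus $W=u(U)$ has dimension $d$. We call $W$ a \emph{$\beta$-cone with vertex $x$}. By (C), applied with $T$ a point,
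\begin{equation}\label{conedim}
\dim W=\dim H-1\geq -K_X\cdot\beta-1.
\end{equation}

We begin with an estimate for the multiplicity of a cone at its vertex.
\begin{lem}\label{conelemma}
Let $\beta$ be unsplit, $L$ an ample $\mathbb{Q}$-divisor with $L\cdot\beta=1$, and $W$ a $\beta$-cone of dimension $d\geq2$ with vertex $x$.
\begin{enumerate}
\item The class of every curve in $W$ is a multiple of $\beta$.
\item We have $\mult_xW\geq L^d\cdot W$.
\item If equality holds in (2), then $\mu^*L-E$ is nef on $\widetilde W$.
\end{enumerate}
\end{lem}
\begin{proof}
If $N$ is a divisor with $N\cdot\beta=0$, then $u^*N$ is a pullback from $M$. It is trivial on $\sigma$, and hence trivial. This gives (1).

Write $u^*L\sim_{\mathbb{Q}}\sigma+\pi^*\psi$. We claim that $\psi$ is ample. Choose an effective divisor in a multiple of $L$ which misses $x$. Its preimage in $U$ is disjoint from $\sigma$, so it is finite and surjective over $M$, and it is finite over $X$. On this preimage $\pi^*\psi$ agrees with the ample class $u^*L$, and the claim follows.

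Let $U'$ be the normalization of the closure of the graph of $U\dashrightarrow\widetilde W$. Let $S$, $P$ and $E'$ be the pullbacks to $U'$ of $\sigma$, $\pi^*\psi$ and $E$. Then $L$ pulls back to $S+P$. Since $u(\sigma)=x$, the Cartier divisor
$$G=E'-S$$
is effective. The support $|E'|$ is the preimage of $x$, so $-S\equiv P$ on $|E'|$. The map $|E'|\to M\times E$ is finite, because $u^{-1}(x)\to M$ is finite. As $\psi$ is ample on $M$ and $-E$ is ample on $E$, we conclude that on $|E'|$ the divisors $-S$ and $-E'$ are nef and their sum is ample.

Let $\delta$ be the degree of $U\to W$. Since $S+P$ is numerically trivial on $S$, and $P^d=0$, we have
$$\delta\,(L^d\cdot W)=(S+P)^d=S\cdot P^{d-1}=-(-S)^d.$$
On the other hand, $\delta\mult_xW=-(-E')^d$. Therefore
$$\delta\,(\mult_xW-L^d\cdot W)=(-S)^d-(-E')^d=\sum_{i=0}^{d-1}G\cdot(-S)^i\cdot(-E')^{d-1-i}.$$
Each term is non-negative, since $G$ is supported in $|E'|$. This proves (2).

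If equality holds, each term vanishes. Then $G\cdot(-S-E')^{d-1}=0$, and so $G=0$. Hence $\mu^*L-E$ pulls back to the nef class $P$ under the surjection $U'\to\widetilde W$, which proves (3).
\end{proof}

Our substitute for Kodaira vanishing is the following. Its proof is that of \cite{MS,Mur}, with singularities allowed away from $x$.
\begin{lem}\label{tracelemma}
Let $V$ be a projective Gorenstein variety of dimension $d\geq 2$, and $L$ an ample line bundle with $K_V\equiv -rL$. Let $\mu:\widetilde V\to V$ be the blow-up of a smooth point $x$, with exceptional divisor $E$, and suppose that $\mu^*L-E$ is nef.
\begin{enumerate}
\item If $r\geq d$, then some section of $L$ does not vanish at $x$.
\item If $r\geq d+1$ and $L^d=1$, then $(V,L)\simeq(\PP^d,\OO(1))$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\fm$ be the ideal of $x$, and let $j$ be an integer with $0\leq j\leq r-d$. We show that
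\begin{equation}\label{jets}
H^0(V,L)\longrightarrow L/\fm^{j+1}L
\end{equation}
is surjective.

Put $A=L\otimes\omega_V^{-1}\equiv(r+1)L$. The class $\mu^*L-tE$ is ample for $0<t<1$, so $\mu^*A-(d+j)E$ is ample. Let $q=p^e$ be large, and put $c=(d+j)q-d+1$. By Serre vanishing, the line bundle
$$\omega_{\widetilde V}\otimes\bigl(\mu^*A(-(d+j)E)\bigr)^{q}=\mu^*(\omega_V\otimes A^q)(-cE)$$
has no $H^1$. Hence $H^1(V,\fm^c\,\omega_V\otimes A^q)=0$.

The ideal $\fm$ is locally generated by $d$ elements and $c>jq+d(q-1)$, so $\fm^c$ is contained in the Frobenius power $I=(\fm^{j+1})^{[q]}$. Thus the global sections of $\omega_V\otimes A^q$ surject onto its quotient by $I$. The trace of Frobenius
$$F^e_*(\omega_V\otimes A^q)\longrightarrow\omega_V\otimes A=L$$
is surjective near the smooth point $x$, and it sends $F^e_*(I\,\omega_V\otimes A^q)$ into $\fm^{j+1}L$. So \eqref{jets} is surjective. Taking $j=0$ gives (1).

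For (2), take $j=1$. We obtain sections $s_0,\dots,s_d$ such that $s_0(x)\neq0$ and $s_1,\dots,s_d$ are local parameters at $x$. Since $L^d=1$, induction on $i$ shows that the common zero set of $s_1,\dots,s_i$ is irreducible, of dimension $d-i$ and degree one. For $i=d$ it is the point $x$. So $s_0,\dots,s_d$ define a finite morphism $V\to\PP^d$ of degree one, which is an isomorphism as $\PP^d$ is normal.
\end{proof}

Next we describe what happens when the Picard rank exceeds one.
\begin{lem}\label{dichotomy}
Let $\beta$ be unsplit, with $-K_X\cdot\beta\geq n$. Then every point of $X$ lies on a $\beta$-curve, and one of the following holds:
\begin{enumerate}
\item $\rho(X)=1$; or
\item $-K_X\cdot\beta=n$, and there is a morphism $f:X\to C$ to a smooth curve, with $f_*\OO_X=\OO_C$, such that the $\beta$-cones are precisely the fibers of $f$ with their reduced structure.
\end{enumerate}
\end{lem}
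\begin{proof}
If some $\beta$-cone is all of $X$, we conclude by Lemma \ref{conelemma}(1). Otherwise \eqref{conedim} shows that $-K_X\cdot\beta=n$, that every $\beta$-cone is a prime divisor, and that the $\beta$-curves with $0\mapsto x$ form a space of dimension at most $n$, for every $x$. By (B), the space of all $\beta$-curves has dimension at least $2n$. So evaluation at $0$ is dominant, and by (D) the $\beta$-curves cover $X$. In particular $D\cdot\beta\geq0$ for every $\beta$-cone $D$.

Suppose that $D\cdot\beta>0$ for some $\beta$-cone $D$. Let $N$ be a divisor with $N\cdot\beta=0$, and let $B\subset X$ be a curve. By (D), $B$ lies in the image of a $\PP^1$-bundle $\Sigma$ over a smooth projective curve, whose fibers are $\beta$-curves. The preimage of $D$ in $\Sigma$ meets every fiber, so it contains a horizontal curve. By Lemma \ref{conelemma}(1), $N$ has degree zero on this curve, as it does on the fibers. Hence $N$ is numerically trivial on $\Sigma$, and $N\cdot B=0$. Thus $\rho(X)=1$.

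Now suppose that $D\cdot\beta=0$ for every $\beta$-cone $D$. By Lemma \ref{conelemma}(1), each cone is numerically trivial on each of the others, so distinct cones are disjoint. They cover $X$, so there are infinitely many of them.

We claim that some non-constant morphism from $X$ to a projective variety contracts all $\beta$-curves. If the Albanese variety of $X$ is non-zero, take the Albanese map. If it is zero, then $\Pic(X)$ is finitely generated. There is then a linear equivalence between two disjoint non-zero effective divisors supported on $\beta$-cones, and we take the resulting map to $\PP^1$.

This morphism contracts every $\beta$-cone, so its image is a curve. Let $f:X\to C$ be its Stein factorization. Each fiber of $f$ is connected and is a disjoint union of $\beta$-cones, so it is supported on a single one.
\end{proof}

The last ingredient is an upper bound to set against Lemma \ref{conelemma}.
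\begin{lem}\label{coniclemma}
Suppose that $\rho(X)=1$, that $\beta$ is unsplit with $-K_X\cdot\beta=n$, and that no $\beta$-cone is equal to $X$. If $D$ is a $\beta$-cone with vertex $x$, then $D$ is a divisor and
$$\mult_xD\leq 2\,D\cdot\beta.$$
\end{lem}
\begin{proof}
By \eqref{conedim}, $D$ is a divisor, and for every $z\in X$ the $\beta$-curves with $0\mapsto z$ form a space of dimension at most $n$. It is enough to find a morphism $g:\PP^1\to X$ of class $\beta$ or $2\beta$ whose image contains $x$ and is not contained in $D$, since then $\mult_xD\leq\deg g^*D$.

By Lemma \ref{dichotomy} there is a $\beta$-curve $f_2$ not contained in $D$. If it passes through $x$ we are done. Otherwise, since $D$ is ample, we may parametrize it so that $f_2(0)=z$ is a point of $D\setminus\{x\}$. By the definition of $D$, there is a $\beta$-curve $f_1$ with $f_1(0)=x$ and $f_1(\infty)=z$.

Let $\mathcal{C}\to\mathbb{A}^1$ be the blow-up of $\PP^1\times\mathbb{A}^1$ at $(\infty,0)$, and let $s$ be the section $\{0\}\times\mathbb{A}^1$. The maps $f_1$ and $f_2$ glue to a map $f:\mathcal{C}_0\to X$ with $f(s(0))=x$. Let $\mathcal{H}\to\mathbb{A}^1$ be the scheme of pairs described in (C). Then
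$$\dim_{[f]}\mathcal{H}\geq 2n+1.$$

Near $[f]$, the fiber $\mathcal{H}_0$ parametrizes pairs $(g_1,g_2)$ of $\beta$-curves with $g_1(0)=x$ and $g_2(0)=g_1(\infty)$. So it has dimension at most $n+n=2n$. Hence some component of $\mathcal{H}$ through $[f]$ dominates $\mathbb{A}^1$. The maps whose image is not contained in $D$ form an open subset of $\mathcal{H}$ containing $[f]$. A general point of this component is therefore the required map $g$, of class $2\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volthm}]
The quadric satisfies $(-K)^n=2n^n$, so we must prove the inequality and show that equality characterizes the quadric. Since $n+1<2n$, every rational curve of anticanonical degree at most $n+1$ has unsplit class. Let $\beta$ be such a class with $-K_X\cdot\beta=n$.

We first show that $\rho(X)=1$. If not, let $f:X\to C$ be the morphism of Lemma \ref{dichotomy}. By (A), some rational curve of anticanonical degree at most $n+1$ is not contracted by $f$. Call its class $\beta'$. By Lemma \ref{conelemma}(1), $f$ is finite on any $\beta'$-cone. This is absurd, because such a cone has dimension at least $n-1\geq2$.

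Put $L=-K_X/n$. If some $\beta$-cone equals $X$, then Lemma \ref{conelemma}(2) gives $L^n\leq1$, and there is nothing more to prove. So assume that none does. Let $x$ be any point of $X$, and let $D$ be a $\beta$-cone with vertex $x$; one exists by Lemma \ref{dichotomy}. Then $D\equiv mL$, where $m=D\cdot\beta$ is a positive integer. Lemmas \ref{conelemma} and \ref{coniclemma} give
\begin{equation}\label{squeeze}
mL^n=L^{n-1}\cdot D\leq\mult_xD\leq 2m.
\end{equation}
Thus $L^n\leq2$, which is the desired inequality. From now on assume that $L^n=2$, so that equality holds throughout \eqref{squeeze}.

\emph{Step 1: $\mu^*L-E$ is nef.} It is nef on $\widetilde D$ by Lemma \ref{conelemma}(3). Since $\widetilde D\equiv m(\mu^*L-2E)$, we have
$$2(\mu^*L-E)\equiv\mu^*L+\tfrac1m\widetilde D.$$
So it is also non-negative on every curve not contained in $\widetilde D$.

\emph{Step 2: $m=1$.} Choose a $\beta$-curve in $D$ which passes through $x$ and through a smooth point of $D\setminus\{x\}$, and lift it to $h:\PP^1\to\widetilde D$. We have $\deg h^*E\geq1$, and Step 1 forces $\deg h^*E=1$. Hence
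$$\deg h^*K_{\widetilde X}=-n+(n-1)=-1,\qquad \deg h^*\widetilde D=m-2m=-m.$$
By adjunction and (B), applied to the hypersurface $\widetilde D\subset\widetilde X$,
$$\dim_{[h]}\Hom(\PP^1,\widetilde D)\geq (m+1)+(n-1)=m+n.$$
Every deformation of $h$ meets $E$, and so is the unique lift of a $\beta$-curve sending some point of $\PP^1$ to $x$. By \eqref{conedim}, these form a space of dimension at most $n+1$. So $m=1$.

In particular $L$ is numerically equivalent to a Cartier divisor, and we may take $L$ to be a line bundle.

\emph{Step 3: $X$ is a quadric.} Step 1 applies to every $x\in X$, so Lemma \ref{tracelemma}(1) shows that $L$ is globally generated. The complete linear system $|L|$ defines a finite morphism $\varphi:X\to\PP^N$, with $\deg\varphi\cdot\deg\varphi(X)=2$.

Suppose that $\deg\varphi=2$. Then $N=n$, and $\varphi$ is a flat double cover of $\PP^n$, possibly inseparable. The quotient $\varphi_*\OO_X/\OO$ is a line bundle $\OO(-t)$, and since $H^1(\PP^n,\OO(t))=0$ we have $\varphi_*\OO_X\simeq\OO\oplus\OO(-t)$. By duality, $\omega_X\simeq\varphi^*\OO(t-n-1)$, so $t=1$. But then $h^0(X,L)=n+2$, contradicting $N=n$.

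So $\varphi$ is birational onto a non-degenerate variety of degree two, that is, onto a quadric in $\PP^{n+1}$. An integral quadric is normal, so $\varphi$ is an isomorphism onto its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KOthm}]
The anticanonical degree of every curve on $X$ is a positive multiple of $n$. By (A), some rational curve has degree exactly $n$, so Theorem \ref{volthm} applies. By Riemann--Roch,
$$\chi(X,tL)=\frac{L^n}{n!}\,t^n-\frac{K_X\cdot L^{n-1}}{2(n-1)!}\,t^{n-1}+\cdots.$$
Taking the $(n-1)$-st finite difference gives
$$\sum_{i=0}^{n-1}(-1)^i\binom{n-1}{i}\chi(X,-iL)=-\frac{(K_X+(n-1)L)\cdot L^{n-1}}{2}=\frac{L^n}{2}.$$
The left side is an integer, so $L^n\geq2$. Thus $(-K_X)^n\geq2n^n$, and $X\simeq Q^n$. Finally $L\simeq\OO(1)$, because $\Pic(Q^n)=\mathbb{Z}\cdot\OO(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjthm}]
By (A) there is a rational curve, of class $\beta$ say, with
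$$(n-1)L\cdot\beta<-K_X\cdot\beta\leq n+1.$$
Since $n\geq3$, we have $L\cdot\beta=1$. So $\beta$ is unsplit, and $r=-K_X\cdot\beta$ is $n$ or $n+1$. We treat the two cases of Lemma \ref{dichotomy} in turn.
\begin{enumerate}
\item Suppose that $\rho(X)=1$, so that $K_X\equiv-rL$. If $r=n$, apply Theorem \ref{KOthm}. If $r=n+1$, then $X$ is itself a $\beta$-cone by \eqref{conedim}. Lemma \ref{conelemma} shows that $L^n=1$ and that $\mu^*L-E$ is nef, and Lemma \ref{tracelemma}(2) gives $(X,L)\simeq(\PP^n,\OO(1))$.

\item Suppose that $r=n$ and that we have the morphism $f:X\to C$. Since the base is a curve and $f_*\OO_X=\OO_C$, a general fiber $F$ is reduced \cite[Corollary 7.3]{Bad}. It is a $\beta$-cone with vertex at any one of its points. Choosing a smooth point, we get $L^{n-1}\cdot F=1$ from Lemma \ref{conelemma}(2). So every fiber has degree one, and, being Cohen--Macaulay, is integral.

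Now let $F$ be any fiber, and $x$ a smooth point of $F$. Equality holds in Lemma \ref{conelemma}(2), so $\mu^*L-E$ is nef on $\widetilde F$. Also $K_F\equiv-nL|_F$, by Lemma \ref{conelemma}(1). Lemma \ref{tracelemma}(2) now gives $(F,L|_F)\simeq(\PP^{n-1},\OO(1))$. By cohomology and base change, $\EE=f_*L$ is locally free of rank $n$ and $(X,L)\simeq(\PP(\EE),\OO(1))$.\qedhere
\end{enumerate}
\end{proof}

In case (3) of Theorem \ref{adjthm}, if $f:\PP(\EE)\to C$ is the projection, then
\begin{equation}\label{scroll}
K_X+nL=f^*(K_C+\det\EE),\qquad\text{with }\deg(K_C+\det\EE)>0.
\end{equation}
Indeed $\deg\EE>0$, and $\deg\EE\geq n\geq3$ if $C\simeq\PP^1$. The corollaries below hold in every characteristic. The second part of the first one is the top-degree case of the theorem of Araujo--Druel--Kov\'acs \cite{ADK}; its extension to smooth toric varieties in positive characteristic is in \cite{FS}.

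\begin{cor}
Let $L$ be an ample line bundle on $X$, and define the sectional genus $g$ by $2g-2=(K_X+(n-1)L)\cdot L^{n-1}$.
\begin{enumerate}
\item We have $g\geq0$. Equality holds if and only if $(X,L)$ is $(\PP^n,\OO(1))$, $(Q^n,\OO(1))$, or $(\PP(\EE),\OO(1))$ for an ample bundle $\EE$ on $\PP^1$.
\item If $H^0(X,\bigwedge^nT_X\otimes L^{-n})\neq0$, then $(X,L)$ is $(\PP^n,\OO(1))$ or $(Q^n,\OO(1))$.
\end{enumerate}
\end{cor}
\begin{proof}
If $K_X+(n-1)L$ is nef, then $g\geq1$. In the three cases of Theorem \ref{adjthm}, $g$ is respectively $0$, $0$, and the genus of $C$. This proves (1). In (2), the divisor $-K_X-nL$ is effective, so $K_X+(n-1)L$ is not nef. Case (3) of Theorem \ref{adjthm} is excluded by \eqref{scroll}.
\end{proof}

\begin{cor}
Let $R$ be a discrete valuation ring, of equal or mixed characteristic, and let $\mathcal{X}$ be a smooth projective $R$-scheme. If the geometric generic fiber is $Q^n$, then so is the geometric special fiber.
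\end{cor}
\begin{proof}
After extending $R$, we may assume that $\OO(1)$ is defined on the generic fiber, whose Picard group it then generates. Since $\mathcal{X}$ is regular and the special fiber is an integral principal divisor, restriction identifies $\Pic(\mathcal{X})$ with this group. So $\OO(1)$ extends to a line bundle $\mathcal{L}$ which is ample over $R$ and satisfies $\omega_{\mathcal{X}/R}\simeq\mathcal{L}^{-n}$. Apply Theorem \ref{KOthm} to the geometric special fiber.
\end{proof}

We close by recording the case of Sommese's conjecture \cite[Conjecture 5.5.1]{BS} which follows directly from Theorem \ref{adjthm}.
\begin{cor}\label{sommese}
Let $Y\subset X$ be a smooth ample divisor, and $q:Y\to Z$ a $\PP^{n-2}$-bundle over a curve. Suppose that $L=\OO_X(Y)$ restricts to $\OO(1)$ on the fibers of $q$. Then either $(X,L)\simeq(Q^3,\OO(1))$, or $(X,L)\simeq(\PP(\EE),\OO(1))$ for an ample bundle $\EE$ on $Z$ and $q$ is the restriction of the projection.
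\end{cor}
\begin{proof}
Let $\ell$ be a line in a fiber of $q$. By adjunction, $(K_X+nL)\cdot\ell=0$. So $K_X+(n-1)L$ is not nef, and Theorem \ref{adjthm} applies. In cases (1) and (2), $Y$ is $\PP^{n-1}$ or $Q^{n-1}$, and among these only $Q^2$ maps onto a curve. In case (3), $f$ contracts $\ell$ by \eqref{scroll}, so $f|_Y$ factors through a morphism $Z\to C$. This morphism has degree one, because the fibers of both $q$ and $f|_Y$ have $L$-degree one.
\end{proof}

\end{document}
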